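\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Homom}{\mathrm{Hom}}
\newcommand{\Der}{\mathrm{Der}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\qed}{\ifhmode\unskip\nobreak\fi\quad\ensuremath\square}
\newenvironment{proof}{\noindent\textbf{Proof}\\}{\qed\par\medskip}
\newcommand{\lead}[1]{\medskip\noindent\textbf{#1:}}

{\theorembodyfont{\slshape}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
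\newtheorem{lemma}[prop]{Lemma}}

\title{The rationality problem for moduli of symplectic vector bundles of all ranks over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a very general complex curve of genus $g \geq 24$, or the curve $y^2 = x^{2g+1}+1$ of such a genus. For every $n \geq 1$ and every line bundle $L$, we decide whether the moduli space of semistable $L$-valued symplectic bundles of rank $2n$ over $X$ is rational. Biswas and Hoffmann showed that it is when $n \deg L$ is odd. We prove that in all other cases it is neither stably nor retract rational, and that all its unirational parametrisations have even degree. The bound on the genus is independent of the rank. The proof attaches a logarithmic $2$-form in characteristic $2$ to the obstruction to a Poincar\'e bundle, and shows that for a suitable point of the moduli space this form cannot move along a rational curve.
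\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X$ denotes a smooth irreducible projective curve of genus $g \geq 2$ over the complex numbers. This section describes the moduli spaces in question and what is known of their birational geometry, and then states the result.

\subsection*{Symplectic bundles and their moduli}

\textbf{Definition:} Let $L \to X$ be a line bundle. An \textsl{$L$-valued symplectic bundle} is a vector bundle $W \to X$ together with an everywhere nondegenerate form $\bigwedge^2 W \to L$.

\medskip
If $W$ has rank $2n$, its degree is $n \deg L$. The semistable $W$ of rank $2n$ have a moduli space $\M_n(X,L)$, an irreducible unirational projective variety of dimension $n(2n+1)(g-1)$, and the stack of all $W$ is smooth and irreducible; see \cite{Fal} and \cite{BHof}. Tensoring by line bundles shows that $\M_n(X,L)$ depends on $L$ only through the parity of its degree. The \textsl{regularly stable} bundles, those which are stable and have automorphism group $\{\pm 1\}$, form a smooth open subset, which is dense if $g \geq 3$. For $n=1$ we recover the moduli space $\mathcal{SU}_X(2,L)$ of rank $2$ bundles with determinant $L$.

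\subsection*{Rationality and its weaker forms}

A variety $M$ over an algebraically closed field is \textsl{stably rational} if some product $M \times \PP^r$ is rational. It is \textsl{retract rational} if there is a dominant morphism $O \to M$, with $O$ open in an affine space, whose generic fibre has a rational point. Following Merkurjev \cite{Mer}, we call $M$ \textsl{$2$-retract rational} if there is such a morphism whose generic fibre has a closed point of odd degree.

Each of these properties implies the next. The last also holds if $M$ has a unirational parametrisation of odd degree, and it is unaffected by extension of the algebraically closed ground field. We use it through the following consequence, obtained by spreading out the closed point:
\begin{quote}
$(*)$ There is a dense open subset of $M$ whose points, over any field $F$, lift to points of $O$ over extensions of $F$ of odd degree.
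\end{quote}

\subsection*{Statement of the main theorem}

\textbf{Motivation:} For $g=2$, Hitching \cite{Hit} covered $\M_2(X,O_X)$ by a family of projective spaces of extensions, with degree $24$, and deduced that its Kodaira dimension is $-\infty$. One would like to know when such a parametrisation can be improved to a birational one.

King and Schofield \cite{KS} proved that $\mathcal{SU}_X(r,L)$ is rational if $r$ and $\deg L$ are coprime. The symplectic counterpart is due to Biswas and Hoffmann \cite{BHof}: \textsl{if $n \deg L$ is odd, then $\M_n(X,L)$ is rational.} If $n \deg L$ is even, a Brauer class of order $2$ obstructs the existence of a Poincar\'e bundle; see Biswas--Holla \cite{BHol}. This class does not in itself prevent rationality. For example, $\M_1(X,O_X) = \PP^3$ in genus $2$ by Narasimhan--Ramanan \cite{NR}, and in every genus the Artin--Mumford invariant of this space vanishes, by Nitsure \cite{Nit}. Moreover, the moduli stack of symplectic bundles is $\mathbb{A}^1$-connected, by Dubey--Pawar \cite{DP}.

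We prove that the converse of the theorem of Biswas and Hoffmann nevertheless holds, on a single curve and in all ranks at once.

\begin{thm} \label{main}
Let $g \geq 24$, and let $X$ be a very general curve of genus $g$, a very general hyperelliptic curve of genus $g$, or the curve $y^2 = x^{2g+1}+1$. For every $n \geq 1$ and every line bundle $L \to X$, the following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The integer $n \deg L$ is odd.
\item $\M_n(X,L)$ is rational.
\item $\M_n(X,L)$ is stably rational.
\item $\M_n(X,L)$ is retract rational.
\item $\M_n(X,L)$ has a unirational parametrisation of odd degree.
\item $\M_n(X,L)$ is $2$-retract rational.
\end{enumerate}
\end{thm}

By \cite{BHof} and the remarks above, what has to be shown is that (vi) fails when $n \deg L$ is even.

\lead{Notation} From now on $g \geq 24$ and $N := 2g+1 \geq 49$. We write $X_0$ for the curve $y^2 = x^N+1$ over $\Qb$.

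\medskip
The proof runs as follows. A point of the moduli space for $X_0$ over a field $K$ gives a Brauer class $\alpha$ with $2\alpha = 0$, and a Pfaffian polynomial $P \in K[x]$ whose zeroes of odd order on $X_0$ split $\alpha$. If $K$ carries a $2$-adic valuation, $\alpha$ reduces to a logarithmic $2$-form $\omega$ over the residue field (Section 2). The splitting condition becomes a system of equations for $\omega$ and the first power sums of the inverse roots of $P$. Although the degree of $P$ and the index of $\alpha$ are unbounded as $n$ varies, \textsl{these equations do not involve $n$}. In Section 3, a degree count on $\PP^1$ shows that a generic solution admits no deformation over a rational curve. In Section 4 we find a $K$-point of the moduli space giving a generic solution, and deduce that no rational curve over $K$ joins it to a constant point. This contradicts (vi). The very general curve is then handled by specialisation.

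The use of differential forms in characteristic $p$ against rationality in characteristic $0$ is due to Koll\'ar \cite{Kol95}, and was extended to stable rationality by Totaro \cite{Tot}; for a version concerning $R$-equivalence, see \cite{A1}. The reduction of Brauer classes to logarithmic forms is the first step of the filtration studied by Bloch and Kato \cite{BK}. In rank $2$, the description of a bundle by points and lines used in Section 4 is the fibration of Alzati and Bolognesi \cite{AB}. Its fibres are birational to $\M_{0,2g}$, and Florence and Reichstein \cite{FR} used quaternion algebras to find forms of this space over nonclosed fields which are not retract rational.

\section{Brauer classes and logarithmic forms}

This short section sets up the passage to characteristic $2$. Background on the Cartier operator and on Merkurjev's theorem may be found in Gille--Szamuely \cite{GS}.

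Let $\kappa$ be a field of characteristic $2$, with separable closure $\kappa^s$. All differential forms are absolute. The Cartier operator $C$ is an additive map defined on closed forms, whose kernel consists of the exact forms. It satisfies $C(c^2\eta) = c\,C(\eta)$ and fixes $\dlog a \wedge \dlog b$.

\lead{Definition} A \textsl{symbol} over $\kappa$ is a nonzero form $\omega \in \Omega^2_\kappa$ which can be written as $\dlog a \wedge \dlog b$ over $\kappa^s$. To a symbol we attach
\[ A := \{ z \in \kappa^{1/2} : d(z^2) \wedge \omega = 0 \}. \]

\begin{lemma} \label{AT}
The set $A$ is a field of degree $4$ over $\kappa$, and the rule $C(z^2\omega) = T(z)\,\omega$ defines a $\kappa$-linear map $T \colon A \to \kappa$ with $T(1)=1$. Both commute with separable extension of $\kappa$.

Suppose $A = \kappa(s_1,s_2)$ and put $a_j = s_j^2$. Let $\ell(z)$ be the coefficient of $s_1s_2$ when $z$ is written in the basis $1,s_1,s_2,s_1s_2$. Then
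\begin{equation} \label{tau}
\omega = \tau^{-2}\, da_1 \wedge da_2 ,
\end{equation}
where $\tau$ is the unique element of $A$ such that $T(z) = \ell(\tau z)$ for all $z$.
\end{lemma}
\begin{proof}
If $\omega = \dlog a \wedge \dlog b$ with $a,b \in \kappa$, then $A = \kappa(\sqrt a,\sqrt b)$. The forms $a\omega$, $b\omega$ and $ab\omega$ are exact, so $T$ is the coefficient of $1$ in the basis $1,\sqrt a,\sqrt b,\sqrt{ab}$. The first assertions follow by Galois descent.

The form $\omega$ is a multiple of $da_1 \wedge da_2$. Since it is closed, the factor lies in $\kappa^2(a_1,a_2)$, so (\ref{tau}) holds for some $\tau \in A$. From $C(z^2 da_1\wedge da_2) = \ell(z)\, da_1 \wedge da_2$ we get $T(\tau z) = \tau^2\ell(z)$. Replacing $z$ by $\tau z$ gives $T(z) = \ell(\tau z)$. This determines $\tau$, because $A$ is a field and $\ell \neq 0$.
\end{proof}

Fix an extension $v$ of the $2$-adic valuation to $\Qb$, and a homomorphism $r \mapsto 2^r$ from $\Q$ to $\Qb^{*}$ extending the usual one on $\Z$. By a \textsl{valued field} we always mean a field $K \supset \Qb$ with a valuation which extends $v$ and has value group $\Q$. Let $k$ be its residue field. The \textsl{reduction} $\overline{a}$ of $a \in K^*$ is the residue class of $2^{-v(a)}a$. The reduction of a nonzero polynomial is defined in the same way, using the least valuation of a coefficient.

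By Merkurjev's theorem, $\Br(K)[2] = K_2(K)/2$. Hence there is a homomorphism
\[ \omega \colon \Br(K)[2] \to \Omega^2_k, \qquad (a,b) \mapsto \dlog \overline a \wedge \dlog \overline b . \]
Indeed, if $a+b=1$ then one of $\overline a$, $\overline b$, $\overline a/\overline b$ and $\overline a+\overline b$ equals $1$, so the Steinberg relation is respected. This homomorphism is compatible with extension of valued fields.

\lead{Definition} Let $F \supset \Qb$ be a field, $\alpha \in \Br(F)[2]$ and $0 \neq P \in F[x]$. The pair $(\alpha,P)$ is \textsl{adapted} if, for each root $x_1$ of $P$ of odd multiplicity with $x_1^N+1 \neq 0$, the class $\alpha$ is split by $F\big(x_1,\sqrt{x_1^N+1}\big)$.

\medskip
Note that in characteristic $2$, a root of odd multiplicity is always separable.

\begin{lemma} \label{reduce}
Let $(\alpha,P)$ be an adapted pair over a valued field $K$. Let $c \in k^s$ be a root of $\overline P$ of odd multiplicity with $c^N \neq 1$. Then $\omega(\alpha) = \dlog(1+c^N) \wedge \dlog c'$ for some nonzero $c' \in k^s$.
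\end{lemma}
\begin{proof}
We may replace $K$ by its strict henselisation. As the value group is divisible and the residue field is separably closed, every finite extension of $K$ then has degree a power of $2$.

By Hensel's lemma, the roots of $P$ which are integral with residue class $c$ are the roots of a factor of $P$ of odd degree. This has an irreducible factor of odd degree and odd multiplicity, which must be linear. Let $x_1 \in K$ be its root. Then $\alpha$ is split by $\sqrt{1+x_1^N}$, so $\alpha = (1+x_1^N, b)$ for some $b \in K^*$. Take $c' = \overline b$.
\end{proof}

\section{A rigidity theorem in characteristic 2}

Here we study the objects produced by Lemma \ref{reduce}. All fields in this section contain $\Fb$.

\subsection*{Configurations}

\textbf{Definition:} A \textsl{configuration} over $\kappa$ is a pair $(\omega,Q)$, where $\omega$ is a symbol and $0 \neq Q \in \kappa[x]$, such that $(1+c^N)\,\omega$ is exact over $\kappa^s$ for every root $c$ of $Q$ of odd multiplicity.

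\lead{Remark} Let $(\alpha,P)$ be an adapted pair over a valued field. By Lemma \ref{reduce}, $(\omega(\alpha),\overline P)$ is a configuration whenever $\omega(\alpha)$ is a symbol. This is so, by the same lemma, if $\omega(\alpha) \neq 0$ and $\overline P$ has a root of odd multiplicity outside $\Fb$.

\medskip
The roots $c$ in the definition are nonzero, since $\omega$ is not exact. Summing over them, each taken once, we put
\[ p_m := \sum_c c^{-m} \in \kappa \quad \hbox{and} \quad \sigma_m := \sqrt{p_m} \qquad (m \geq 1). \]
Thus $\sum_{m \geq 1} p_m x^m = xQ'/Q$, and $\sigma_{2m} = \sigma_m^2$.

\begin{lemma} \label{eqs}
Each $\sigma_m$ belongs to $A$, and $T(\sigma_m) = \sigma_{m+N}$ for odd $m$.
\end{lemma}
\begin{proof}
We may work over $\kappa^s$. Exactness of $(1+c^N)\omega$ means that $c^{N/2} \in A$ and $T(c^{N/2}) = 1$. For odd $m$ we have
\begin{equation} \label{root}
c^{-m/2} = c^{-(m+N)/2} \cdot c^{N/2},
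\end{equation}
and the first factor on the right is a scalar. Now apply $T$ and sum over $c$.
\end{proof}

\subsection*{Genericity of configurations}

Let $I := \{1,3,5,7,9,11\}$. Write $\Der(A,\kappa)$ for the $\kappa$-vector space of derivations of $A$ which map $\kappa$ into itself. For $\partial \in \Der(A,\kappa)$, the commutator $[\partial,T] \colon A \to \kappa$ is $\kappa$-linear and kills $1$. For odd $m$, Lemma \ref{eqs} shows that $T(\sigma_m)$ is a square in $A$, so it is killed by $\partial$. We therefore have a $\kappa$-linear map
\[ \rho \colon \Der(A,\kappa) \to \TT, \qquad \partial \mapsto \big( [\partial,T], (\partial\sigma_m)_{m \in I} \big), \]
where
\[ \TT := \left\{ (\theta,(\eta_m)) \in \Homom_\kappa(A/\kappa,\kappa) \oplus A^I : \theta(\sigma_m) = T(\eta_m) \hbox{ for } m \in I \right\}. \]
This space has dimension $21$, as we see from the exact sequence
\begin{equation} \label{Tseq}
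0 \to (\Ker T)^I \to \TT \to \Homom_\kappa(A/\kappa,\kappa) \to 0 .
\end{equation}

\lead{Definition} A configuration is \textsl{generic} if $\rho$ is surjective.

\medskip
This condition depends only on $\omega$ and $p_1,\ldots,p_{11}$. It persists under separable extension of $\kappa$, since derivations extend.

\begin{lemma} \label{generate}
For a generic configuration, the $\sigma_m$ with $m \in I$ generate $A$ over $\kappa$. In particular, $Q$ has a root of odd multiplicity outside $\Fb$.
\end{lemma}
\begin{proof}
Otherwise $\sigma_m = b_m + c_m s$ for some $s \in A \setminus \kappa$ and $b_m,c_m \in \kappa$. Then $\partial\sigma_m \equiv c_m \partial s$ modulo $\kappa(s)$, so the image of $\Der(A,\kappa)$ in $(A/\kappa(s))^I$ has dimension at most $2$. But that of $(\Ker T)^I$ has dimension at least $6$.
\end{proof}

\begin{lemma} \label{example}
Let $h \geq 6$, and let $a$, $b$ and $u_{j1},u_{j2},u_{j3}$ for $1 \leq j \leq h$ be indeterminates over $\Fb$. Let $k$ be a field generated by these and by elements $x_j$ satisfying
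\[ 1+x_j^N = a u_{j1}^2 + b u_{j2}^2 + ab\, u_{j3}^2 . \]
Then $\big( \dlog a \wedge \dlog b, \ \prod_j (x-x_j) \big)$ is a generic configuration over $k$.
\end{lemma}
\begin{proof}
As $N$ is odd, $k$ is separable over $\Fb(a,b,u_{jl})$, and the pair is clearly a configuration. The field $A = k(\sqrt a,\sqrt b)$ is separable over $\Fb(\sqrt a,\sqrt b,u_{jl})$. We thus obtain an element of $\Der(A,k)$ by prescribing $\partial u_{jl} \in k$ and $\partial\sqrt a, \partial \sqrt b \in A$ at will.

Firstly, take $\partial\sqrt a = \partial\sqrt b = 0$. Then $[\partial,T]=0$. Since
\[ x_j^{N/2} = 1 + u_{j1}\sqrt a + u_{j2}\sqrt b + u_{j3}\sqrt{ab}, \]
the $\partial(x_j^{N/2})$ are arbitrary elements of $\Ker T$. Each $x_j$ is a square in $A$, so by (\ref{root}),
\[ \partial\sigma_m = \sum_j x_j^{-(m+N)/2}\, \partial(x_j^{N/2}). \]
The $x_j$ are distinct and nonzero, so the Vandermonde matrix occurring here has rank $6$. Hence the image of $\rho$ contains $(\Ker T)^I$.

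Secondly, take the $k$-linear derivations $\partial/\partial\sqrt a$, $\partial/\partial\sqrt b$ and $\sqrt b\,\partial/\partial\sqrt a$. The values of $[\partial,T]$ on $(\sqrt a,\sqrt b,\sqrt{ab})$ are $(1,0,0)$, $(0,1,0)$ and $(0,0,b)$ respectively. We conclude by (\ref{Tseq}).
\end{proof}

\subsection*{Configurations over the projective line}

For the rest of this section, $k$ is finitely generated over $\Fb$ and $(\omega,Q)$ is a configuration over $\kappa = k(t)$. Let $\cO$ be the structure sheaf of $\PP^1_k$, and $\cA$ its integral closure in $A$, a locally free sheaf of rank $4$. The sheaf of absolute differentials of $\PP^1_k$ is
\[ \Omega = (\Omega^1_k \otimes_k \cO) \oplus \cO(-2), \]
so \textsl{every subsheaf of $\Omega$ has degree at most $0$}.

Let $\fp$ be a closed point. We extend its normalised valuation to a valuation $v_\fp$ of $A$, whose ring is $\cA_\fp$. As $A^2 \subset \kappa$, the ramification index is $1$ or $2$. Hence $\cA_\fp = \cO_\fp[s_1,s_2]$, where the elements $a_j = s_j^2$ satisfy one of the following.
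\begin{itemize}
\item[(U)] The classes of $a_1$ and $a_2$ in the residue field have independent differentials. Then $v_\fp(A^*) = \Z$.
\item[(R)] The element $a_1$ is a uniformiser of $\cO_\fp$, and the class of $a_2$ is not a square. Then $v_\fp(A^*) = \frac12\Z$.
\end{itemize}
In both cases, $da_1$ and $da_2$ are part of a basis of $\Omega_\fp$.

\begin{lemma} \label{special}
Let $\fp$ be $0$ or $\infty$. Suppose $\omega$ is regular at $\fp$, with restriction $\omega_\fp \in \Omega^2_k$. Scale $Q$ so that it is regular at $\fp$ with nonzero restriction $Q_\fp \in k[x]$, and suppose that $(\omega_\fp,Q_\fp)$ is a configuration.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The functions $p_1,\ldots,p_g$ are regular at $\fp$, and their values there are the corresponding sums for $Q_\fp$.
\item If $(\omega_\fp,Q_\fp)$ is generic, so is $(\omega,Q)$.
\end{enumerate}
\end{lemma}
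\begin{proof}
Let $\pi$ be a uniformiser at $\fp$. Since $\omega_\fp \neq 0$, formula (\ref{tau}) shows that we are in case (U) and that $\tau$ is a unit. By Lemma \ref{AT}, then, $T(\cA_\fp) = \cO_\fp$, and modulo $\pi$ the pair $(\cA_\fp,T)$ becomes the field and linear form attached to $\omega_\fp$.

(i) The difficulty is that roots of $Q$ may tend to $0$ at $\fp$. With a new variable $w$, put
\[ S := \sum_{m \geq 1} \sigma_m w^m = \sum_c \frac{w}{w+\sqrt c} \in A(w), \]
and extend $T$ linearly over $\kappa(w)$. The even part of the series $S$ is $S^2$, so Lemma \ref{eqs} gives
\begin{equation} \label{series}
w^N \big( T(S) + S^2 \big) + S^2 = \sum_{j=1}^{g} p_j w^{2j}.
\end{equation}
Let $\cO'$ be the localisation of $\cO_\fp[w]$ at the prime $(\pi)$. Then $\cA_\fp \otimes \cO'$ is a discrete valuation ring with fraction field $A(w)$. Now $S^2$ is the value of $xQ'/Q$ at $x=w^2$, so it lies in $\cO'$ and reduces to the same expression for $Q_\fp$. Therefore $S$ lies in $\cA_\fp \otimes \cO'$ and reduces to the series attached to $Q_\fp$. So the left side of (\ref{series}) lies in $\cO'$ and reduces to its counterpart for $(\omega_\fp,Q_\fp)$. The same then holds for the right side, which proves (i).

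(ii) Since $11 \leq g$, the $\sigma_m$ with $m \in I$ lie in $\cA_\fp$ and reduce to those of $Q_\fp$. The equations of $\TT$ therefore define a surjection
\[ \Homom(\cA_\fp/\cO_\fp,\cO_\fp) \oplus \cA_\fp^I \to \cO_\fp^I , \]
whose kernel is a lattice in $\TT$ reducing to the space $\TT$ of $(\omega_\fp,Q_\fp)$.

Let $\partial$ be a derivation of $\cA_\fp/\pi$ preserving $k$. It kills the classes of $a_1$ and $a_2$. As $d\pi, da_1, da_2$ are part of a basis of $\Omega_\fp$, we can lift $\partial|_k$ to a derivation of $\cO_\fp$ killing $\pi$, $a_1$ and $a_2$. This extends to $\cA_\fp$ with arbitrary values on $s_1$ and $s_2$. Thus $\partial$ lifts, and (ii) follows from Nakayama's lemma.
\end{proof}

At an arbitrary closed point $\fp$, we measure the poles of $T$ and $\sigma_m$ by
\[ \lambda := \max_{z \neq 0} \big( v_\fp(z) - v_\fp(Tz) \big) \quad \hbox{and} \quad h_m := \max\big( 0, -v_\fp(\sigma_m) \big). \]
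These are nonnegative elements of $\frac12\Z$. The next lemma is where a large genus helps.

\begin{lemma} \label{poles}
We have $h_m \leq m\lambda/N$ for $1 \leq m < N$.
\end{lemma}
\begin{proof}
Let $\mu = h_j/j$ be the largest of the ratios $h_m/m$ in this range. We may suppose that $\mu > 0$ and, since $h_{2j} = 2h_j$, that $N/2 < j < N$. Then $m = 2j-N$ is odd with $1 \leq m < N$, and $T(\sigma_m) = \sigma_j^2$. Hence $2j\mu \leq \lambda + m\mu$, that is, $N\mu \leq \lambda$.
\end{proof}

\subsection*{The degree count}

\begin{thm} \label{rigid}
If $(\omega,Q)$ is a generic configuration over $k(t)$, then $\omega \in \Omega^2_k$, and $p_m \in k$ for all $m < N$.
\end{thm}
\begin{proof}
Let $\cD$ be the coherent sheaf of derivations of $\cA$ which preserve $\cO$. By genericity, $\rho(\cD)$ is a vector bundle on $\PP^1_k$ with generic fibre $\TT$. We estimate its degree from both sides.

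\medskip\noindent\textsl{Step 1: two determinants.} The forms $da_1$, $da_2$ locally generate a subbundle $\cV \subset \Omega$ of rank $2$. Put $\delta := -\deg \cV \geq 0$. Let $\cD_0 \subset \cD$ consist of the $\cO$-linear derivations. We claim that
\[ \deg \cA = -\delta \quad \hbox{and} \quad \deg \cD_0 = 0. \]
One can pass between any two pairs of generators of $A$ over $\kappa$ by changing one generator at a time. Such a change replaces $s_1$, say, by $z+Js_1$ with $z,J \in \kappa(s_2)$. It multiplies both $1 \wedge s_1 \wedge s_2 \wedge s_1s_2$ and $da_1 \wedge da_2$ by $J^2$. Hence $\det\cA \cong \det\cV$.

The sheaf $\cD_0$ is locally free over $\cA$ on $\partial/\partial s_1$ and $\partial/\partial s_2$. The same change multiplies their exterior product by $J^{-1}$, whose norm to $\kappa$ is $J^{-4}$. Therefore
\[ \det \cD_0 \cong (\det\cA)^{2} \otimes \mathrm{Nm}\big(\textstyle\bigwedge^2_{\cA}\cD_0\big) \cong \cO . \]

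\medskip\noindent\textsl{Step 2: the lower bound.} A derivation of $\cO_\fp$ extends to $\cA_\fp$ exactly when it kills $a_1$ and $a_2$. Thus $\cD/\cD_0 = (\Omega/\cV)^*$. A locally free quotient of this bundle has the form $(\cV'/\cV)^*$ for a subbundle $\cV' \subset \Omega$, and so has degree $-\delta - \deg\cV' \geq -\delta$. The same bound follows for every quotient sheaf. By Lemma \ref{generate}, the map $\rho$ is injective on $\cD_0$. Hence
\begin{equation} \label{lower}
\deg \rho(\cD) \geq -\delta .
\end{equation}

The form $T$ identifies $\det(\Ker T)$ with $\det A$, so (\ref{Tseq}) identifies $\det\TT$ with $(\det A)^5$. Fix a closed point $\fp$ with uniformiser $\pi$. In a $\kappa$-vector space whose determinant is identified with $(\det A)^j$, we say that a lattice has \textsl{index} $i$ if its determinant is $\pi^{-i}(\det\cA_\fp)^j$. Let $i_\fp$ be the index of $\rho(\cD_\fp)$. Then $\deg\rho(\cD) = -5\delta + \sum_\fp i_\fp \deg\fp$, and (\ref{lower}) becomes
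\begin{equation} \label{sum}
\sum_\fp i_\fp \deg \fp \geq 4\delta \geq 0 .
\end{equation}

\medskip\noindent\textsl{Step 3: a local estimate.} We show that
\begin{equation} \label{local}
i_\fp \leq 1 + 3\lambda + \sum_{m \in I} \big( 4h_m - \lfloor h_m+\lambda \rfloor \big).
\end{equation}
For $r \in v_\fp(A^*)$, the lattice $A_r := \{ z \in A : v_\fp(z) \geq -r \}$ has index $4r$. By the definition of $\lambda$ we have $T(A_r) = \pi^{-\lfloor r+\lambda \rfloor}\cO_\fp$. So $A_r \cap \Ker T$ has index $4r - \lfloor r+\lambda \rfloor$.

Let $\cD' \subset \cD_\fp$ consist of the derivations which preserve the maximal ideal of $\cA_\fp$. In case (U) the condition is $\partial\pi \in \pi\cO_\fp$, so $\cD'$ has colength at most $1$. In case (R) it is $\partial s_1 \in s_1\cA_\fp$, and the colength is at most $2$.

Every $\partial \in \cD'$ satisfies $v_\fp(\partial z) \geq v_\fp(z)$ for all $z \in A$. Hence $\partial\sigma_m \in A_{h_m}$, so the index of $\rho(\cD') \cap (\Ker T)^I$ is at most the sum appearing in (\ref{local}). Furthermore,
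\[ v_\fp([\partial,T]z) \geq v_\fp(z) - \lambda . \]
Taking $z = s_1$, $s_2$ and $s_1s_2$, we see that the image of $\rho(\cD')$ in $\Homom_\kappa(A/\kappa,\kappa)$ has index at most $3\lambda$ in case (U), and at most $3\lambda-1$ in case (R). Adding the three contributions gives (\ref{local}) in both cases.

\medskip\noindent\textsl{Step 4: the sign of $i_\fp$.} Suppose $\lambda < 1$. Then $T(\cA_\fp) = \cO_\fp$, and Lemma \ref{poles} gives $h_m = 0$ for all $m<N$. So $\rho(\cD_\fp)$ lies in the intersection of $\TT$ with $\Homom(\cA_\fp/\cO_\fp,\cO_\fp) \oplus \cA_\fp^I$, which has index $0$. Thus $i_\fp \leq 0$.

We claim that $i_\fp < 0$ whenever $\lambda \geq 1$. Put $H := \sum_{m \in I} h_m$, and recall that $N \geq 49$. By Lemma \ref{poles} we have $H \leq 36\lambda/49$. If $\lambda \geq 6$, we use $\lfloor h_m+\lambda \rfloor \geq h_m+\lambda-\frac12$ in (\ref{local}) to obtain
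\[ i_\fp \leq 4 - 3\lambda + 3H \leq 4 - \tfrac{39}{49}\lambda < 0 . \]
Otherwise $e := \lfloor \lambda \rfloor$ lies between $1$ and $5$. Since $\lambda \leq e+\frac12$, we get from (\ref{local}) and Lemma \ref{poles} that
\[ i_\fp \leq \tfrac52 - 3e + 4H \quad \hbox{and} \quad 2H \leq \sum_{m \in I} \left\lfloor \frac{m(2e+1)}{49} \right\rfloor . \]
The resulting bounds are as follows, and they prove the claim.
\[ \begin{array}{c|ccccc}
e & 1 & 2 & 3 & 4 & 5 \\ \hline
\hbox{bound for } 2H & 0 & 1 & 3 & 4 & 6 \\
\hbox{bound for } i_\fp & -1/2 & -3/2 & -1/2 & -3/2 & -1/2
\end{array} \]

\medskip\noindent\textsl{Step 5: conclusion.} By (\ref{sum}) and Step 4, we have $\lambda<1$ at every closed point. Hence $T(\cA) = \cO$, and the $\sigma_m$ with $m<N$ are global sections of $\cA$. In particular, $p_m = \sigma_m^2$ lies in $k$.

By Lemma \ref{generate} we can choose generators $s_1,s_2$ of $A$ among these $\sigma_m$. The field $k(s_1,s_2)$ consists of global sections of $\cA$, so $T$ maps it into $k$. The element $\tau$ of Lemma \ref{AT} therefore lies in $k(s_1,s_2)$, and (\ref{tau}) shows that $\omega \in \Omega^2_k$.
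\end{proof}

\section{Proof of the main theorem}

We now prove Thm.\ \ref{main}. The first task is to carry Thm.\ \ref{rigid} back to characteristic $0$.

\subsection*{Adapted pairs along a rational curve}

\begin{prop} \label{curve}
Let $K$ be a valued field whose residue field $k$ is finitely generated over $\Fb$. Let $(\alpha,P)$ be an adapted pair over $K(t)$, where $\alpha$ is unramified at $0$ and $\infty$, and $P \in K[t,x]$ satisfies $P(0,x) \neq 0$. Suppose that
\[ (\omega^\circ,Q^\circ) := \big( \omega(\alpha(0)), \overline{P(0,x)} \big) \]
is a generic configuration. Then $\omega(\alpha(\infty)) = \omega^\circ$. In particular, $\alpha(\infty) \neq 0$.
\end{prop}
\begin{proof}
For $r \in \Q$, the rule $v_r(\sum c_it^i) = \min(v(c_i)+ir)$ makes $K(t)$ a valued field. Its residue field is $k(t)$, where we again write $t$ for the class of $2^{-r}t$. Let $\omega_r \in \Omega^2_{k(t)}$ be the form attached to $\alpha$ by $v_r$. The reduction of a polynomial $F = \sum F_it^i$ with $F_i \in K[x]$ is $F^{(r)} = \sum \overline{F_i}\,t^i$, summed over those $i$ for which $v(F_i)+ir$ is least.

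Write $\alpha = \sum_j (a_j,b_j)$ with $a_j,b_j \in K[t]$. Call $r$ \textsl{critical} if, for one of the polynomials $a_j$, $b_j$, $P$, the minimum is attained more than once. There are finitely many critical values, and on each complementary interval the reductions are independent of $r$. For any $r$ and small $\epsilon>0$, the polynomials $F^{(r+\epsilon)}$ and $F^{(r-\epsilon)}$ are the terms of $F^{(r)}$ of lowest and of highest degree in $t$.

If $f$ is regular at $0$ with $f(0)=1$, then $\dlog f$ and $\dlog f \wedge \dlog t$ are regular at $0$ and restrict to zero there. It follows that
\begin{itemize}
\item[(a)] $\omega_r - \omega_{r+\epsilon}$ is regular at $0$ with restriction zero;
\item[(b)] $\omega_r - \omega_{r-\epsilon}$ is regular at $\infty$ with restriction zero.
\end{itemize}

Call $r$ \textsl{good} if $\omega_r = \omega^\circ$, and $P^{(r)}$ has the same sums $p_1,\ldots,p_g$ as $Q^\circ$. Note that if $r$ is not critical and $\omega_r = \omega^\circ$, then $P^{(r)} = t^iQ$ with $Q \in k[x]$, and $(\omega^\circ,Q)$ is a configuration over $k$. Indeed, it is one over $k(t)$ by Lemma \ref{reduce}, and exactness, being detected by $d$ and $C$, descends. If $r$ is good, this configuration is generic.

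We show that all $r$ are good, working down from $+\infty$. Write $\alpha = \alpha'+(t,f)$, where $f$ and the entries of the quaternion algebras making up $\alpha'$ are units at $t=0$. As $\alpha$ is unramified there, $f(0)$ is a square and $\alpha(0) = \alpha'(0)$. Hence $\omega_r = \omega(\alpha(0))$ for $r \gg 0$, and large $r$ are good. In the same way, $\omega_r = \omega(\alpha(\infty))$ for $r \ll 0$.

Now let $r$ be critical with $r+\epsilon$ good, and write $P^{(r+\epsilon)} = t^iQ$. By (a), the form $\omega_r$ is regular at $0$ with restriction $\omega^\circ$, so it is nonzero. By Lemma \ref{generate}, the polynomial $Q$ has a root of odd multiplicity outside $\Fb$. Since $t^{-i}P^{(r)}$ restricts to $Q$ at $t=0$, one of the roots of $P^{(r)}$ specialising to this root also has odd multiplicity, and it too lies outside $\Fb$. By Lemma \ref{reduce}, therefore, $(\omega_r,P^{(r)})$ is a configuration. It is generic by Lemma \ref{special} (ii). By Thm.\ \ref{rigid}, the form $\omega_r$ and the sums $p_1,\ldots,p_g$ are constant, so $r$ is good by Lemma \ref{special} (i).

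Finally, $\omega_{r-\epsilon} = \eta + \eta' \wedge \dlog t$ for some forms $\eta,\eta'$ over $k$. By (b) we have $\eta'=0$ and $\eta = \omega^\circ$. Applying Lemma \ref{special} (i) at $\infty$, we see that $r-\epsilon$ is good. This completes the induction.
\end{proof}

\subsection*{The Pfaffian of a symplectic bundle}

In this subsection and the next, we work over $\Qb$ with the curve $X_0$. Let $o$ be its point at infinity, and put
\[ L_i := O_{X_0}\big((2g+i)\,o\big) \qquad (i=0,1). \]
The sections of $L_0$ are the polynomials in $x$ of degree at most $g$. We fix $n$ and $i$ with $ni$ even, and write $\M := \M_n(X_0,L_i)$.

An $L_0$-valued symplectic bundle $W$ of rank $2n$ has $\chi(W) = 2n$. Call $W$ \textsl{nonspecial} if $H^1(W)=0$ and the evaluation map $H^0(W) \otimes O_{X_0} \to W$ is generically bijective. This is an open condition. Let $R_0$ parametrise nonspecial bundles $W$ together with a basis of $H^0(W)$. Let $R_1$ parametrise the same data together with a Lagrangian subspace $\Lambda \subset W|_o$.

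A point of $R_0$ is determined by the subsheaf $W^* \subset O_{X_0}^{2n}$ and the Gram matrix of the basis. Thus $R_0$ is locally closed in the product of a Quot scheme and an affine space, and $R_0$ and $R_1$ are quasiprojective. They are smooth and irreducible because the stack of symplectic bundles is. We will see below that they are nonempty.

The group $G := \mathrm{GL}_{2n}/\{\pm1\}$ acts on $R_i$ by change of basis. The Pfaffian of the Gram matrix is a nonzero polynomial $P(x)$ of degree at most $gn$, and it defines a $G$-invariant morphism $R_i \to \PP^{gn}$.

Given $(W,\Lambda)$, the sections of $W(o)$ with polar part in $\Lambda$ form an $L_1$-valued symplectic bundle $\widetilde W$. This identifies pairs $(W,\Lambda)$ with pairs $(\widetilde W,\widetilde\Lambda)$, where $\widetilde\Lambda \subset \widetilde W|_o$ is Lagrangian: one recovers $W$ as the sections of $\widetilde W$ whose value at $o$ lies in $\widetilde\Lambda$.

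The open subset of $R_i$ where $W$ (if $i=0$) or $\widetilde W$ (if $i=1$) is regularly stable is a $G$-torsor over a smooth variety $U_i$. Here $U_0$ is open in $\M$, while $U_1$ is open in an \'etale locally trivial bundle of Lagrangian Grassmannians over the regularly stable locus of $\M$. Let $\alpha \in \Br(U_i)[2]$ be the obstruction to lifting this torsor to $\mathrm{GL}_{2n}$.

\begin{lemma} \label{adapted}
For any field $F \supset \Qb$ and any $F$-point of $U_i$, the values of $\alpha$ and $P$ at that point form an adapted pair.
\end{lemma}
\begin{proof}
Let $x_1$ be a root of $P$ of odd multiplicity $m$, with $x_1^N+1 \neq 0$. Enlarging $F$, we may assume that there is an $F$-point $z = (x_1,y_1)$ of $X_0$, and we must show that $\alpha=0$.

The determinant of the evaluation map $O_{X_0}^{2n} \to W$ is $P$, and $x-x_1$ is a local parameter at $z$. So the stalk of the cokernel at $z$ has dimension $m$. Over the $G$-torsor above our point, these stalks form a $\mathrm{GL}_{2n}$-equivariant vector bundle of rank $m$, on which $-1$ acts as $-1$. Its endomorphism algebra descends to a central simple $F$-algebra of degree $m$ and class $\alpha$. Since $m$ is odd and $2\alpha=0$, we have $\alpha=0$.
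\end{proof}

When $i=1$, we will also need to lift curves from $\M$ to $U_1$.

\begin{lemma} \label{lift}
There are dense open subsets $U \subset U_i$ and $\M^\circ \subset \M$, with $\M^\circ$ smooth, such that $U$ surjects onto $\M^\circ$ and is open in a torsor under a vector bundle over $\M^\circ$.
\end{lemma}
\begin{proof}
For $i=0$, take $U = \M^\circ = U_0$. Let $i=1$. A general $\widetilde W$ satisfies $H^0(\widetilde W(-2o)) = 0$. For this holds if
\[ \widetilde W(-2o) = \big( M \oplus K_{X_0}M^{-1}(-o) \big)^{\oplus n}, \]
where $M$ is a noneffective line bundle of degree $g-1$. By Serre duality and Riemann--Roch, $H^0(\widetilde W(-o))$ then has dimension $n$, and it injects into the fibre at $o$. The form on $\widetilde W(-o)$ takes values in $K_{X_0}(o)$, all of whose sections vanish at $o$. So the image is Lagrangian.

This gives a section of the bundle of Lagrangian Grassmannians over a dense open subset of $\M$. The Lagrangians transverse to it form a torsor under a vector bundle. Let $U$ be the intersection of this torsor with $U_1$, and $\M^\circ$ the image of $U$.
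\end{proof}

\subsection*{A point which cannot be joined to a constant one}

Give the field $\Qb(a,b,u_{j1},u_{j2},u_{j3})$, where $1 \leq j \leq gn$, the Gauss valuation. Let $K$ be obtained from its henselisation by adjoining elements $x_j$ with
\begin{equation} \label{point}
1+x_j^N = au_{j1}^2 + bu_{j2}^2 - ab\,u_{j3}^2 .
\end{equation}
This extension is unramified, so $K$ is a henselian valued field whose residue field is as in Lemma \ref{example}.

\begin{prop} \label{stuck}
Every dense open subset of $\M^\circ$ contains a $K$-point $\xi$ with the following property. If $K'/K$ is an extension of odd degree, then no morphism $\PP^1_{K'} \to \M$ sends $0$ to $\xi$ and $\infty$ to a $\Qb$-point of $\M^\circ$.
\end{prop}
\begin{proof}
Consider the irreducible threefold
\[ Y := \{ (x,u) \in \mathbb{A}^1 \times \mathfrak{sl}_2 : u^2 = x^N+1 \neq 0 \}, \]
on which $\mathrm{PGL}_2$ acts by conjugation. Take $g$ points $(x_j,u_j)$ of $Y$ with distinct $x_j$. Let $V \supset O_{X_0}^2$ be the rank $2$ bundle obtained by allowing, at each of the $2g$ points $(x_j,y)$ of $X_0$, a simple pole along the $y$-eigenline of $u_j$. The determinant, multiplied by $\prod_j(x-x_j)$, is an $L_0$-valued symplectic form on $V$.

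If the $u_j$ are all diagonal, then $V$ is the sum of two line bundles, each given by $g$ points with distinct $x$-coordinates, and so $H^1(V)=0$. Hence there is a dense invariant open subset $Y^\circ \subset Y^g$ on which $V$ is nonspecial, the standard basis of $O_{X_0}^2$ being a basis of $H^0(V)$. The fibre $V|_o$ is the standard symplectic plane.

To a point of $(Y^\circ)^n$ we assign the orthogonal sum $W = V_1 \oplus \cdots \oplus V_n$, with the form on $V_l$ multiplied by $(-1)^l$. If $i=1$, then $n$ is even, and we let $\Lambda$ be the sum of the diagonals in the spaces $V_{2l-1}|_o \oplus V_{2l}|_o$. We obtain a morphism
\[ (Y^\circ)^n \to R_i \]
which is equivariant for the diagonal homomorphism $\mathrm{PGL}_2 = \mathrm{SL}_2/\{\pm1\} \to G$. The Pfaffian of the image point is $\pm\prod_{j=1}^{gn}(x-x_j)$.

Now twist this morphism by the $\mathrm{PGL}_2$-torsor of the quaternion algebra $D = (a,b)$ over $\Qb(a,b)$. The twist of $Y$ consists of pairs $(x,u)$, where $u$ is a pure quaternion with $u^2 = x^N+1 \neq 0$. So (\ref{point}) defines a $K$-point of the twist of $Y^{gn}$. It is generic over $\Qb(a,b)$, and hence lies in the twist of $(Y^\circ)^n$. Its image is a $K$-point of the twist $R_i^D$.

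The variety $R_i^D$ is smooth and geometrically irreducible, and $K$ is henselian. By the implicit function theorem, we can move this point by an arbitrarily small amount so that it lies over $U$ and over the given open subset of $\M^\circ$. Let $\xi_1 \in U(K)$ and $\xi \in \M^\circ(K)$ be its images. The $G$-torsor above $\xi_1$ is induced from that of $D$, so $\alpha(\xi_1) = (a,b)$. A small displacement does not alter the reduction of the Pfaffian. By Lemma \ref{example}, therefore, the pair $(\alpha,P)$ at $\xi_1$ reduces to a generic configuration. This remains true over $K'$, since the residue field extension has odd degree and so is separable.

Suppose there were a morphism as in the statement. The torsor of Lemma \ref{lift} becomes trivial over the semilocal ring of $\PP^1_{K'}$ at $\{0,\infty\}$. So the morphism lifts, near these two points, to a map into $U$ sending $0$ to $\xi_1$ and $\infty$ to a $\Qb$-point. By Lemma \ref{adapted}, pulling back $\alpha$ and $P$ gives a pair which satisfies the hypotheses of Prop.\ \ref{curve}. But $\alpha(\infty)=0$ because $\Br(\Qb)=0$, a contradiction.
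\end{proof}

We can now prove Thm.\ \ref{main} for $X_0$. Suppose $\M$ is $2$-retract rational by way of $O \to \M$, and choose $\xi$ in the open subset given by $(*)$. Over some $K'$ of odd degree, $\xi$ lifts to $O$. Join this lift by a straight line to a $\Qb$-point of $O$ lying over $\M^\circ$. The image of the line in $\M$ contradicts Prop.\ \ref{stuck}.

\subsection*{Very general curves}

Let $B$ be a smooth irreducible variety over $\Qb$ which carries a family of smooth pointed curves of genus $g$, with fibre $(X_0,o)$ at a point $b_0$. We choose $B$ to dominate either the moduli space of curves or its hyperelliptic locus. The marked section extends $L_i$ to the family. The spaces $\M_n(X_b,L_i)$ are the fibres of a projective morphism $\mathbf{M} \to B$, and $\mathbf{M}$ is the good quotient, by a reductive group, of a variety which is smooth over $B$; see \cite{Fal}.

\begin{lemma} \label{resolve}
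There is a smooth projective morphism $\widetilde{\mathbf{M}} \to B$ whose fibres are resolutions of those of $\mathbf{M}$, isomorphic to them over their smooth loci.
\end{lemma}
\begin{proof}
By Luna's slice theorem \cite{Lun}, $\mathbf{M}$ is \'etale locally of the form $Z/\!/H$. Here $H$ is reductive, $Z$ is an affine $H$-variety with a fixed point $z$, and $Z \to B$ is smooth and $H$-invariant. Let $E$ be the relative tangent space at $z$. As $H$ is reductive, there is an equivariant morphism $Z \to E$ sending $z$ to $0$ whose differential is the identity on $E$. Then $Z \to B \times E$ is \'etale at $z$. By Luna's fundamental lemma, $Z/\!/H \to B \times (E/\!/H)$ is \'etale at the image of $z$.

Thus $\mathbf{M}$ is \'etale locally a product over $B$. We take for $\widetilde{\mathbf{M}}$ a resolution of $\mathbf{M}$ which is functorial for smooth morphisms (\cite{Kol07}, Thm.\ 3.36). It is then \'etale locally the product of $B$ with a resolution of $E/\!/H$.
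\end{proof}

Two rational points of a projective variety are \textsl{$R$-equivalent} if they are linked by a chain of morphisms from $\PP^1$ defined over the ground field. We quote two facts, for which see Koll\'ar \cite{Kol04}.
\begin{itemize}
\item On a projective scheme over a discrete valuation ring, $R$-equivalent points of the generic fibre specialise to $R$-equivalent points of the special fibre.
\item On a smooth projective rationally connected variety over a large field of characteristic $0$, such as a henselian valued field, two $R$-equivalent points are the images of $0$ and $\infty$ under a single morphism from $\PP^1$.
\end{itemize}

Since $\Qb(\!(q)\!)$ has infinite transcendence degree, there is an arc $\mathrm{Spec}\,\Qb[[q]] \to B$ through $b_0$ whose generic point maps to that of $B$. Suppose the geometric generic fibre of $\mathbf{M}$ is $2$-retract rational. After replacing $q$ by a root of itself, there is a morphism $O \to \widetilde{\mathbf{M}}_{\Qb(\!(q)\!)}$ satisfying $(*)$.

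Take $\xi$ as in Prop.\ \ref{stuck}, and any $\xi' \in \M^\circ(\Qb)$. By smoothness, both extend to $K[[q]]$-points of $\widetilde{\mathbf{M}}$ over the arc, whose generic points lie in the open subset given by $(*)$. These generic points lift to $O$ over an extension of $K(\!(q)\!)$ of odd degree, and so become $R$-equivalent there. The residue field $K'$ of this extension has odd degree over $K$.

By the first fact, $\xi$ and $\xi'$ are $R$-equivalent over $K'$ on the fibre $\widetilde{\mathbf{M}}_{b_0}$, which is smooth, projective and unirational. By the second, they are joined by a single rational curve over $K'$. Its image in $\M$ contradicts Prop.\ \ref{stuck}.

Hence the geometric generic fibre of $\mathbf{M}$ is not $2$-retract rational. A very general complex member of the family $B$ is obtained from the geometric generic one by extension of the algebraically closed ground field. As $n$ and $i$ were arbitrary with $ni$ even, Thm.\ \ref{main} is proved. \qed

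\section{Applications and future work}

The theorem turns a modular property into a birational one.

\begin{cor}
Let $X$ be as in Thm.\ \ref{main}. Then $\M_n(X,L)$ is stably rational if and only if there is a Poincar\'e bundle over some dense open subset of it.
\end{cor}
\begin{proof}
If $n\deg L$ is odd, both statements hold by \cite{BHof}. If it is even, the first fails by Thm.\ \ref{main}, and the second because the obstruction class is nonzero \cite{BHol}.
\end{proof}

The method also provides infinitely many examples over $\Q$ in each genus.

\begin{cor}
Let $g \geq 24$, and let $f \in \Z[x]$ be monic of degree $2g+1$ and congruent to $x^{2g+1}+1$ modulo $2$. Then the conclusion of Thm.\ \ref{main} holds for the curve $y^2=f(x)$.
\end{cor}
\begin{proof}
Replace $x^N+1$ by $f$ in the definition of an adapted pair, in (\ref{point}) and in the definition of $Y$. The reductions to characteristic $2$ are unchanged, and so are the proofs.
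\end{proof}

Our argument leaves several questions untouched. It says nothing for $g \leq 23$, and so nothing about the Coble quartic or about the space studied in \cite{Hit}. Some condition on the genus is needed, as $\M_1(X,O_X) = \PP^3$ for $g=2$. We have not tried to optimise the number $24$, but Step 4 in the proof of Thm.\ \ref{rigid} requires in any case that $\sum_{m \in I}(1-3m/N) > 3$, and for small $g$ no choice of $I$ achieves this.

Nor do we know whether the theorem holds for \textsl{every} curve of large genus, since the proof depends on the reduction of the curve at the prime $2$. Finally, the obstruction found here concerns rational curves rather than zero-cycles. It would be interesting to know whether a resolution of $\M_n(X,L)$ admits an integral decomposition of the diagonal when $n \deg L$ is even.

\end{document}
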